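\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\RR}{RR}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sort}{Sort}

\title{Rank-Ramsey Graphs with Arbitrarily Large Polynomial Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Rank-Ramsey problem of Beniamini, Linial and Shraibman asks how many vertices a graph can have if its clique number and the real rank of $A+I$ are both small, where $A$ is the adjacency matrix. We show that bounded clique number is compatible with every polynomial gap between order and rank. For every large constant $s$, we construct $K_s$-free graphs on $N$ vertices for which $A+I$ has rank $N^{O(s^{-0.369})}$. Ramsey's theorem forces rank $N^{\Omega(1/s)}$, so the best exponent is $s^{-\Theta(1)}$. Earlier constructions had rank about $N^{2/3}$ even when logarithmic cliques were allowed. We also treat the diagonal case, where clique number and rank are both at most $t$. We prove that (a) such graphs can have $t^{\Omega(\log t)}$ vertices, and (b) a quasipolynomial upper bound on their order is equivalent to the log-rank conjecture.
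\end{abstract}

\section{Introduction}
\label{sec:intro}

Our subject is a linear-algebraic version of Ramsey's problem, introduced by Beniamini, Linial and Shraibman~\cite{BLS}. Throughout, ranks are over $\mathbb{R}$, logarithms are to base $2$, and $J$ is the all-ones matrix.

\paragraph{Rank-Ramsey graphs.}
For a graph $G$ with adjacency matrix $A_G$, write $M_G=A_G+I$. The \emph{complement rank} of $G$ is $\crk(G)=\rank(M_G)$. It differs by at most one from the rank of the adjacency matrix of the complement graph. Informally, $G$ is \emph{Rank-Ramsey} if its clique number $\omega(G)$ and its complement rank are both small. Let
\[
\RR(s,r)=\max\{|V(G)| : \omega(G)\le s,\ \crk(G)\le r\}.
\]
An independent set of $G$ indexes an identity submatrix of $M_G$, so it has at most $\crk(G)$ vertices. The Erd\H{o}s--Szekeres bound on Ramsey numbers~\cite{ES} therefore gives
\begin{equation}
\label{eq:ramsey}
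\RR(s,r)<\binom{s+r}{s}\le (r+1)^s .
\end{equation}

For ordinary Ramsey numbers, random graphs show that the degree of the polynomial in \eqref{eq:ramsey} must grow linearly with $s$. Those graphs have essentially full rank, so they give no information about $\RR(s,r)$. This leads to the basic question about Rank-Ramsey graphs of bounded clique number.

\paragraph{Question I.}
Is there an absolute constant $C$ such that $\RR(s,r)=O_s(r^{C})$ for every fixed $s$? Or, for every $\varepsilon>0$, are there $N$-vertex graphs of bounded clique number and complement rank at most $N^{\varepsilon}$?

\medskip
Beniamini, Linial and Shraibman gave two constructions with a polynomial gap between order and complement rank. The first has bounded clique number (as low as $41$) and complement rank $N^{1-\delta}$ for a small constant $\delta>0$. The second has complement rank about $N^{2/3}$, but its clique number is logarithmic. We know of no better published bounds.

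\subsection{Solution to Question I}

Our main result shows that the second alternative holds. It holds even if we forbid a complete bipartite subgraph instead of a clique.

\begin{restatable}[Bounded Clique Number]{theorem}{Main}
\label{thm:main}
Let $k\ge2$ be an integer and let $d=16k\cdot3^k$. For every integer $N\ge 2^{d/64}$, there is an $N$-vertex graph $G$ with no $K_{d,d}$ subgraph such that
\[
\crk(G)\le N^{136\,(2/3)^k}.
\]
In particular, $\omega(G)<2d$.
\end{restatable}

To express this in terms of $\RR$, put $\gamma=\log_3(3/2)=0.3690\ldots$. Given $s\ge576$, take the largest $k$ with $32k\cdot 3^k\le s$. Then $3^k=\Omega(s/\log s)$, and $(3/2)^k=(3^k)^\gamma$. Applying the theorem with $N=\lfloor r^{(3/2)^k/136}\rfloor$ gives the following.

\begin{corollary}[Off-diagonal Rank-Ramsey Numbers]
\label{cor:off}
There is an absolute constant $c>0$ such that, for every $s\ge576$ and all sufficiently large $r$,
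\[
r^{\,c\,(s/\log s)^{\gamma}}\le \RR(s,r)\le (r+1)^{s}.
\]
\end{corollary}

So the degree of growth of $\RR(s,r)$ in $r$ is $s^{\Theta(1)}$. We do not determine the correct power of $s$, which lies between $\gamma$ and $1$. We have also not optimized constants, and Theorem~\ref{thm:main} does not improve on~\cite{BLS} for small clique numbers.

\subsection{The Diagonal Case and the Log-Rank Conjecture}

The log-rank conjecture of Lov\'asz and Saks~\cite{LS} states that the deterministic communication complexity $D(h)$ of a Boolean matrix $h$ is at most polylogarithmic in $\rank(h)$. It was the main motivation of~\cite{BLS}, where it is observed that Rank-Ramsey graphs separate communication from log-rank. We show that there is also a reduction in the opposite direction.

Let $\Cov_0(h)$ be the least number of all-zero rectangles that cover the zero entries of $h$. Let $\Cov(\rho)$ be the maximum of $\Cov_0(h)$ over Boolean matrices of rank at most $\rho$.

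\begin{restatable}[Rectangle Covers and Rank-Ramsey Graphs]{theorem}{Covers}
\label{thm:covers}
For all integers $t,\rho\ge1$,
\[
\RR(t,t)\le t\cdot\Cov(t+1),
\qquad
\RR\big((\rho+1)^2,(\rho+1)^2\big)\ge\left\lfloor\frac{\Cov(\rho)}{2\rho+1}\right\rfloor .
\]
Consequently, the log-rank conjecture holds if and only if $\RR(t,t)\le 2^{(\log t)^{O(1)}}$.
\end{restatable}

Pabbaraju~\cite{Pab} recently proved an optimal lower bound for the Clique versus Independent Set problem, sharpening results of G\"o\"os~\cite{Goos} and of Balodis, Ben-David, G\"o\"os, Jain and Kothari~\cite{BBGJK}. Applying Theorem~\ref{thm:covers} to the matrices of~\cite{Pab} gives a superpolynomial diagonal bound.

\begin{restatable}[Diagonal Rank-Ramsey Numbers]{corollary}{Diagonal}
\label{cor:diag}
$\RR(t,t)\ge t^{\Omega(\log t)}$.
\end{restatable}

Recall that $D(h)\ge\log\Cov_0(h)$. By the first inequality of Theorem~\ref{thm:covers}, any asymptotic improvement of the exponent in Corollary~\ref{cor:diag} would therefore give a superquadratic lower bound for the log-rank conjecture. No such bound is known.

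\subsection{Application: Fooling Sets}

Call a set of $1$-entries of a Boolean matrix \emph{$s$-fooling} if every all-ones rectangle contains at most $s$ of them. The case $s=1$ is the usual notion of a fooling set. Dietzfelbinger, Hromkovi\v{c} and Schnitger~\cite{DHS} showed that fooling sets have size at most quadratic in the rank. No fixed polynomial bound survives when $s$ is an arbitrary constant, because the diagonal of $M_G$ is an $\omega(G)$-fooling set. Corollary~\ref{cor:off} thus yields:

\begin{corollary}[Fooling Sets vs.\ Rank]
For every $s\ge576$ and all sufficiently large $r$, some Boolean matrix of rank at most $r$ has an $s$-fooling set of size $r^{\Omega((s/\log s)^\gamma)}$.
\end{corollary}

\section{Overview of Techniques}
\label{sec:overview}

We outline the two arguments here and indicate where their ingredients come from. The full proofs are in Sections~\ref{sec:main} and~\ref{sec:covers}.

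\paragraph{Bounded clique number.}
Erd\H{o}s's first-moment argument~\cite{Erdos} needs only one property of a random graph: a fixed set of $2d$ vertices spans a biclique with probability $2^{-\Omega(d^2)}$. We construct a random Boolean matrix that has this property, although the logarithm of its rank is much smaller than $d$.

Give each vertex $n$ random labels from $[q]$. For each of the $n$ coordinates, also choose a random symmetric $q\times q$ sign matrix. A pair of vertices reads one sign from each matrix, and we apply a Boolean function $f$ to these $n$ signs. As in the work of Nisan and Wigderson~\cite{NW}, the resulting matrix has rank roughly $q^{\deg f}$.

If the $2d$ vertices have distinct labels in every coordinate, then different pairs read independent signs. Dependence comes only from repeated labels, and for large $q$ each repetition has probability $q^{-\Omega(1)}$. We therefore want a function $f$ that remains far from constant after many of its inputs are fixed, many more than its degree.

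We use the $k$-fold iterate of Ambainis's four-variable function~\cite{Amb}, which has degree $2^k$. O'Donnell, Sun, Tan, Wright and Zhao~\cite{OSTWZ} showed that $\Omega(3^k)$ constraints, even parity constraints, are needed to make it constant. We need a quantitative statement for ordinary restrictions: fixing $j$ inputs creates bias at most $j/3^k$. It follows that a vertex behaves randomly unless it repeats $\Omega(3^k)$ labels. This gives a biclique probability of $2^{-\Omega(d^2)}$ for $d=3^k\log q$, while the logarithm of the rank is $O(2^k\log q)$.

All of these parameters are constants. To reach $N$ vertices, we take the entrywise product of $\Theta((\log N)/d)$ independent copies. The product is still Boolean, the ranks at most multiply, and the biclique probability drops to $N^{-2d}$.

Both constructions of~\cite{BLS} have a counterpart here. Their second construction applies Boolean functions to random graphs, and their first passes to subgraphs of strong products. The product step is a form of the randomized graph products of Berman and Schnitger~\cite{BS} and Feige~\cite{Feige}. Alon and Szegedy~\cite{AS} used such products to construct nearly orthogonal sets of vectors. The Gram matrices of those sets have low rank and $K_s$-free support, but they are not Boolean.

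\paragraph{The diagonal case.}
If the zeros of $h$ are hard to cover, then by linear programming duality there is a distribution on them under which every all-zero rectangle has small mass. A matrix of rank $\rho$ has only $2^{O(\rho^2)}$ maximal all-zero rectangles. Hence we can draw a large sample from this distribution that has only $O(\rho^2)$ points in each rectangle. We join two sample points when they lie in a common all-zero rectangle. The resulting graph has small cliques, and the product argument of~\cite{DHS} bounds its complement rank.

\section{Rank-Ramsey Graphs of Bounded Clique Number}
\label{sec:main}

This section proves our main theorem.

\Main*

We use the standard inequality $\rank(P\circ Q)\le\rank(P)\rank(Q)$, where $\circ$ denotes the entrywise product.

\subsection{A Function That Is Hard to Bias}

Define
\[
\Sort(z_1,z_2,z_3,z_4)=\tfrac12\,(z_1z_3+z_2z_3+z_1z_4-z_2z_4).
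\]
On $\{-1,1\}^4$, this equals $z_1z_3$ if $z_1=z_2$, and $z_1z_4$ otherwise. So it takes values in $\{-1,1\}$. Let $f_0(z)=z$, and for $k\ge1$ let
\[
f_k(y^{1},y^{2},y^{3},y^{4})=\Sort\big(f_{k-1}(y^{1}),f_{k-1}(y^{2}),f_{k-1}(y^{3}),f_{k-1}(y^{4})\big),
\]
where $y^1,\dots,y^4$ are disjoint blocks of $4^{k-1}$ variables. The following properties are immediate by induction.
\begin{enumerate}
\item[(i)] $f_k$ is a multilinear polynomial that maps $\{-1,1\}^{4^k}$ to $\{-1,1\}$, and $f_k(1,\dots,1)=1$.
\item[(ii)] $f_k$ has $4^{2^k-1}$ monomials, each of degree $2^k$.
\end{enumerate}
By multilinearity, if $y\in[-1,1]^{4^k}$, then $f_k(y)$ is the expectation of $f_k$ on independent signs with means $y_1,y_2,\dots$. In particular, $|f_k(y)|\le1$.

\begin{lemma}[Bias Bound]
\label{lem:bias}
For every $y\in[-1,1]^{4^k}$, we have $|f_k(y)|\le 3^{-k}\|y\|_1$.
\end{lemma}

\begin{proof}
We first show that
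\begin{equation}
\label{eq:sort}
|\Sort(z)|\le\|z\|_1/3\qquad\text{for all } z\in[-1,1]^4.
\end{equation}
The coordinate hyperplanes cut $[-1,1]^4$ into $16$ boxes. On each box, the two functions $\pm\Sort(z)-\|z\|_1/3$ are multilinear, so they attain their maxima at corners. It is therefore enough to check $z\in\{-1,0,1\}^4$. There are three cases.
\begin{itemize}
\item If $\|z\|_1\le1$, then every monomial vanishes and $\Sort(z)=0$.
\item If $\|z\|_1=2$, then at most one monomial is nonzero, so $|\Sort(z)|\le1/2<2/3$.
\item If $\|z\|_1\ge3$, then $|\Sort(z)|\le1\le\|z\|_1/3$.
\end{itemize}
This proves \eqref{eq:sort}. The lemma is trivial for $k=0$. For $k\ge1$, \eqref{eq:sort} and induction give
\[
|f_k(y)|\le\frac13\sum_{i=1}^4|f_{k-1}(y^i)|\le 3^{-k}\sum_{i=1}^4\|y^i\|_1=3^{-k}\|y\|_1. \qedhere
\]
\end{proof}

\subsection{A Random Matrix of Constant Rank}

Fix $k\ge2$ and set
\[
n=4^k,\qquad q=2^{16k},\qquad d=16k\cdot3^k,\qquad \theta=3^k/4.
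\]
Then $d$ is even and $d\ge288$. Since $32k\cdot12^k\le256^k$ for $k\ge2$, these parameters satisfy
\begin{equation}
\label{eq:params}
2dn\le\sqrt q,\qquad q^{\theta/2}=2^{d/8}.
\end{equation}

Let $V$ be a set of $N$ vertices. For each coordinate $u\in[n]$, make the following choices, all independently.
\begin{itemize}
\item Each vertex $v\in V$ receives a uniformly random label $\ell_u(v)\in[q]$.
\item The matrix $g_u\in\{-1,1\}^{q\times q}$ is symmetric, has ones on the diagonal, and has independent uniform signs above the diagonal.
\end{itemize}
Define $V\times V$ matrices $F$ and $B$ by
\[
F(v,w)=f_k\Big(\big(g_u(\ell_u(v),\ell_u(w))\big)_{u\in[n]}\Big),\qquad B=\frac{J+F}{2}.
\]
By (i), $B$ is a symmetric $0/1$ matrix with ones on the diagonal.

\begin{lemma}[Rank Bound]
\label{lem:rank}
For every outcome of the random choices, $\log\rank(B)\le 17k\cdot2^k$.
\end{lemma}

\begin{proof}
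For each $u$, the matrix $\big(g_u(\ell_u(v),\ell_u(w))\big)_{v,w}$ has at most $q$ distinct rows, so its rank is at most $q$. By (ii), $F$ is a linear combination of $4^{2^k-1}$ entrywise products, each involving $2^k$ of these matrices. Hence
\[
\rank(B)\le1+4^{2^k-1}q^{2^k}\le(4q)^{2^k}=2^{(16k+2)2^k}.
\]
Finally, $16k+2\le17k$ because $k\ge2$.
\end{proof}

\subsection{Bounding the Probability of a Biclique}

\begin{lemma}[Bicliques Are Unlikely]
\label{lem:biclique}
Let $X,Y\subseteq V$ be disjoint sets of size $d$. Then
\[
\Pr\big[B(v,w)=1\text{ for all }v\in X,\ w\in Y\big]\le2^{-d^2/32}.
\]
\end{lemma}

\begin{proof}
List the vertices of $X\cup Y$ as $v_1,\dots,v_{2d}$. Let
\[
S_j=\{u\in[n] : \ell_u(v_j)=\ell_u(v_i)\text{ for some } i<j\}
\]
be the set of coordinates in which $v_j$ repeats an earlier label. Call $v_j$ \emph{bad} if $|S_j|>\theta$, and \emph{good} otherwise. These notions depend only on the labels.

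\paragraph{Few vertices are bad.}
Condition on all labels of $v_1,\dots,v_{j-1}$. The events $u\in S_j$ are then independent, and each has probability at most $2d/q$. Let $a=\lfloor\theta\rfloor+1$. By a union bound and \eqref{eq:params}, the conditional probability that $v_j$ is bad is at most
\[
\binom na\left(\frac{2d}{q}\right)^{a}\le\left(\frac{2dn}{q}\right)^a\le q^{-\theta/2}=2^{-d/8}.
\]
Whether an earlier vertex is bad is determined by the labels we conditioned on. So any specified $d/2$ vertices are all bad with probability at most $2^{-d^2/16}$. Therefore
\begin{equation}
\label{eq:bad}
\Pr[\text{at least $d/2$ of the $2d$ vertices are bad}]\le2^{2d}\cdot2^{-d^2/16}.
\end{equation}

From now on, fix labels for which fewer than $d/2$ vertices are bad. The remaining randomness lies in the matrices $g_u$. Call $\{v_i,v_j\}$ a \emph{good pair} if it consists of a good vertex of $X$ and a good vertex of $Y$. There are at least $d^2/4$ good pairs. Arrange them in nondecreasing order of $i+j$, breaking ties arbitrarily.

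\paragraph{Each good pair reads many unused signs.}
Fix a good pair $\{v_i,v_j\}$ and a coordinate $u\notin S_i\cup S_j$. In coordinate $u$, the vertex $v_i$ is the first in the list to carry its label, and the same is true of $v_j$. In particular, the two labels differ. So $g_u(\ell_u(v_i),\ell_u(v_j))$ is one of the independent uniform signs of $g_u$. We call it a \emph{fresh sign} of the pair.

No earlier good pair reads this sign. Indeed, suppose that a different pair $\{v_{i'},v_{j'}\}$ reads it. After swapping $i'$ and $j'$ if necessary, we have $\ell_u(v_{i'})=\ell_u(v_i)$ and $\ell_u(v_{j'})=\ell_u(v_j)$. Then $i'\ge i$ and $j'\ge j$, and at least one inequality is strict. Hence $i'+j'>i+j$.

\paragraph{Each good pair fails with constant probability.}
Condition on all the independent signs except the fresh signs of $\{v_i,v_j\}$. By the previous paragraph, this determines $B$ on every earlier good pair. The conditional expectation of $F(v_i,v_j)$ is $f_k(y)$, where $y_u=0$ for $u\notin S_i\cup S_j$ and $y_u\in\{-1,1\}$ otherwise. Both vertices are good, so $\|y\|_1\le2\theta=3^k/2$. Lemma~\ref{lem:bias} gives $f_k(y)\le1/2$. Thus $B(v_i,v_j)=1$ with conditional probability at most $3/4$.

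By the chain rule, $B$ equals $1$ on all good pairs with probability at most
\[
(3/4)^{d^2/4}\le2^{-d^2/16}.
\]
Adding \eqref{eq:bad}, the probability in the lemma is at most $(2^{2d}+1)\,2^{-d^2/16}$. This is at most $2^{-d^2/32}$, since $d\ge288$ implies $d^2/32\ge 2d+1$.
\end{proof}

\subsection{Concluding with a Product of Independent Copies}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=\lceil64(\log N)/d\rceil$. The assumption $N\ge2^{d/64}$ gives $m\le128(\log N)/d$. Let $B_1,\dots,B_m$ be independent copies of $B$ on the same vertex set $V$, each with its own labels and sign matrices. The matrix $B_1\circ\dots\circ B_m$ is symmetric and $0/1$, with ones on the diagonal. So it equals $M_G$ for a graph $G$ on $V$. By Lemma~\ref{lem:rank},
\[
\log\crk(G)\le m\cdot17k\cdot2^k\le\frac{128\log N}{16k\cdot3^k}\cdot17k\cdot2^k=136\left(\frac23\right)^k\log N.
\]

Two disjoint $d$-sets $X,Y$ are completely joined in $G$ exactly when every $B_i$ equals $1$ on $X\times Y$. By Lemma~\ref{lem:biclique} and independence, this has probability at most
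\[
2^{-md^2/32}\le N^{-2d}.
\]
There are fewer than $N^{2d}$ choices of $(X,Y)$. So the expected number of completely joined pairs is less than $1$, and some outcome $G$ contains no $K_{d,d}$. Since $K_{2d}$ contains $K_{d,d}$, this graph also has $\omega(G)<2d$.
\end{proof}

\begin{remark}[Deterministic Construction]
For fixed $k$, such a graph can be found in deterministic time polynomial in $N$. The event that $B_i$ equals $1$ on $X\times Y$ depends on a bounded number of random choices, each from a set of bounded size. So the expected number of completely joined pairs, conditioned on any partial assignment of the choices, can be computed in polynomial time. The method of conditional expectations then applies.
\end{remark}

\section{From Rectangle Covers to Rank-Ramsey Graphs}
\label{sec:covers}

We now turn to the diagonal case. We use three published results. The first combines the analysis of the greedy covering algorithm with linear programming duality.

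\begin{fact}[Lov\'asz~\cite{Lov}]
\label{fact:greedy}
Let $\mathcal R$ be a family of subsets of a finite nonempty set $Z$, and suppose that the smallest cover of $Z$ by members of $\mathcal R$ has size $\tau$. Then there is a probability distribution $\mu$ on $Z$ with $\mu(R)\le(1+\ln|Z|)/\tau$ for every $R\in\mathcal R$.
\end{fact}

\begin{fact}[Lov\'asz and Saks~\cite{LS}]
\label{fact:ls}
Every nonconstant Boolean matrix $h$ satisfies
\[
D(h)=O\big((1+\log\Cov_0(h))\,(1+\log\rank(h))\big).
\]
\end{fact}

\begin{fact}[{Pabbaraju~\cite[Section 4]{Pab}}]
\label{fact:pab}
There are constants $a,b>0$ with the following property. For every sufficiently large $n$, there is a Boolean matrix $h$ whose $1$-entries can be partitioned into at most $2^{an}$ rectangles, and for which $\Cov_0(h)\ge2^{bn^2}$.
\end{fact}

\Covers*

\begin{proof}
We prove the two inequalities and then deduce the equivalence.

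\paragraph{The upper bound.}
Suppose that $\omega(G)\le t$ and $\crk(G)\le t$. The Boolean matrix $h=J-M_G$ has rank at most $t+1$ and a zero diagonal. If $X\times Y$ is an all-zero rectangle of $h$, then $X\cap Y$ is a clique of $G$. So each such rectangle covers at most $t$ diagonal entries, and $|V(G)|\le t\cdot\Cov_0(h)$.

\paragraph{Low rank gives few maximal rectangles.}
For the lower bound, let $h$ have rank at most $\rho$ and $\Cov_0(h)=\Cov(\rho)$. Put $N=\lfloor\Cov(\rho)/(2\rho+1)\rfloor$, and assume $N\ge1$, since otherwise there is nothing to prove.

Deleting repeated rows and columns changes neither the rank nor $\Cov_0$. A row is determined by its entries in a set of columns that spans the column space, and likewise for columns. So we may assume that $h$ has at most $2^\rho$ rows and at most $2^\rho$ columns.

Let $X\times Y$ be a nonempty maximal all-zero rectangle. Then $Y$ is the set of common zeros of the rows in $X$. It is therefore also the set of common zeros of at most $\rho$ rows that have the same span. By maximality, $Y$ determines $X$. Hence there are at most
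\[
(2^\rho+1)^\rho\le2^{\rho(\rho+1)}
\]
such rectangles.

\paragraph{Sampling zero entries.}
Apply Fact~\ref{fact:greedy} to the set $Z$ of zero entries and the family of all-zero rectangles. Since $|Z|\le4^\rho$, we have $1+\ln|Z|\le2\rho+1$. So we obtain a distribution $\mu$ on $Z$ under which every all-zero rectangle has mass at most $1/N$.

Draw $(x_1,y_1),\dots,(x_N,y_N)$ independently from $\mu$, and let $p=(\rho+1)^2\ge4$. A fixed all-zero rectangle contains at least $p$ of the samples with probability at most
\[
\binom Np N^{-p}\le\frac1{p!}\le2^{-p}.
\]
Since $p>\rho(\rho+1)$, a union bound over the maximal rectangles shows that, for some outcome, every all-zero rectangle contains fewer than $p$ samples. Here samples are counted with multiplicity. Fix such an outcome.

\paragraph{Constructing the graph.}
Let $G$ have vertex set $[N]$, and join distinct $i,j$ when $h(x_i,y_j)=h(x_j,y_i)=0$. For all $i,j$, including $i=j$, we have
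\[
M_G(i,j)=\big(1-h(x_i,y_j)\big)\big(1-h(x_j,y_i)\big).
\]
Each factor defines a matrix of rank at most $\rho+1$, so $\crk(G)\le p$. If $Q$ is a clique of $G$, then $\{x_i:i\in Q\}\times\{y_i:i\in Q\}$ is an all-zero rectangle that contains every sample indexed by $Q$. So $\omega(G)<p$, and $\RR(p,p)\ge N$.

\paragraph{The equivalence.}
Suppose that the log-rank conjecture holds. Since $\Cov_0(h)\le2^{D(h)}$, the function $\Cov(\rho)$ is then quasipolynomial in $\rho$. By the first inequality, $\RR(t,t)$ is quasipolynomial in $t$. Conversely, suppose that $\RR(t,t)$ is quasipolynomial. By the second inequality, so is $\Cov(\rho)$, and Fact~\ref{fact:ls} gives the log-rank conjecture.
\end{proof}

\Diagonal*

\begin{proof}
Take $a,b$ from Fact~\ref{fact:pab}, and increase $a$ if necessary so that it is an integer. A partition of the $1$-entries into $2^{an}$ rectangles writes a matrix as a sum of $2^{an}$ matrices of rank one. Hence $\Cov(2^{an})\ge2^{bn^2}$ for all large $n$.

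Given a large $t$, choose the largest $n$ with $(2^{an}+1)^2\le t$. Then $n=\Theta(\log t)$. Since $\RR$ is nondecreasing in both arguments, Theorem~\ref{thm:covers} gives
\[
\RR(t,t)\ge\left\lfloor\frac{2^{bn^2}}{2^{an+1}+1}\right\rfloor=2^{\Omega(\log^2t)}. \qedhere
\]
\end{proof}

\end{document}
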